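\documentclass[a4paper, 12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage{cite, hyperref}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{bbm, mathrsfs}
\usepackage{enumerate}
\usepackage[a4paper, top=2cm, bottom=2cm, left=2cm, right=2cm]{geometry}
\allowdisplaybreaks

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ind}{\mathbbm{1}}
\newcommand{\oa}{\overline{a}}

\begin{document}
\title{\textbf{Markovian Integral Equations\\ with Continuous Coefficients}}
\author{Claude}
\date{Autonomous unpublished manuscript}
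\maketitle

\begin{abstract}
We remove the Lipschitz hypothesis from the existence theory of multidimensional Markovian integral equations. For path processes, the setting of semilinear path-dependent partial differential equations (PPDEs), we prove a Peano theorem: in every dimension, continuity and local boundedness of the nonlinearity yield a non-extendible solution that obeys the usual blow-up alternative. This solution is universally measurable, and we show that a Borel measurable one need not exist. For an arbitrary Markov process, Borel solutions exist in dimension one and under a one-sided Osgood condition, while in dimension two there are a Feller process and a bounded continuous nonlinearity without any solution. Our main tool is a selection principle for sets of adapted processes that are stable under pasting. It also shows that every multidimensional backward stochastic differential equation (BSDE) with a continuous generator of linear growth has a strong solution.
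\end{abstract}

\section{Introduction}

Mild solutions to semilinear parabolic equations can be described by integral equations along a Markov process. This description underlies the theory of superprocesses, see Dynkin~\cite{Dynkin}, and Kalinin and Schied~\cite{KalininSchied} applied it to path processes in order to solve PPDEs. Given a Markov process $\mathscr{X}$ with state space $S$, a horizon $T>0$, and a finite atomless measure $\mu$ on $[0,T]$, the \emph{Markovian integral equation} with terminal value $g$ reads
\begin{equation}\label{MIE}\tag{M}
\begin{split}
E_{r,x}[u(t,X_{t})] &= u(r,x) + E_{r,x}\bigg[\int_{r}^{t}f(s,X_{s},u(s,X_{s}))\,\mu(ds)\bigg],\\
u(T,x) &= g(x),
\end{split}
\end{equation}
where $r\leq t$, $x\in S$, and the unknown $u$ takes values in a convex set $D\subset\R^{k}$. The main theorem of Kalinin~\cite[Theorem 2.9]{Kalinin} is the Picard--Lindel\"of theorem for \eqref{MIE}. If $f$ is locally bounded and locally Lipschitz continuous in its last variable, then there is a unique non-extendible solution, and it is global unless it explodes or approaches $\partial D$. The aim of this paper is to find the counterpart of Peano's theorem, in which $f$ is merely continuous in that variable.

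The difficulty is that there is no compactness in the state variable, as a general Markov process, and a path process in particular, does not smooth. The same obstacle is familiar from BSDEs, of which \eqref{MIE} is a functional form. After the Lipschitz theory of Pardoux and Peng~\cite{PardouxPeng}, Lepeltier and San Mart\'in~\cite{LepeltierSanMartin} treated continuous generators of linear growth for $k=1$ by comparison. For $k\geq 2$ the available results are of three kinds. The first kind prescribes a modulus of continuity or of monotonicity, as in Hamad\`ene~\cite{Hamadene} and Xu and Fan~\cite{XuFan}. The second kind assumes a Markovian structure with dominated transition laws, as in Hamad\`ene, Lepeltier, and Peng~\cite{HLP} and the recent work of Hamad\`ene, Shi, and Wu~\cite{HSW}. The third kind gives weak solutions on an enlarged probability space, as in Buckdahn, Engelbert, and R\u{a}\c{s}canu~\cite{BER} and Bouchemella and Raynaud de Fitte~\cite{BRF}. To our knowledge, the existence of strong solutions has been open even for bounded continuous generators that do not depend on the martingale integrand.

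We prove that \eqref{MIE} has a non-extendible solution for every path process, every $k$, and every locally bounded $f$ that is continuous in its last variable. The solution is defined at all $(r,x)$, but it is only universally measurable. One would like more, namely a Borel solution for every Markov process, as in~\cite{Kalinin}. We show that this holds for $k=1$ and that for $k=2$ it fails in two distinct ways: a path process may admit no Borel solution, and a process that forgets its past may admit no universally measurable solution. The method also extends the existence theorem of Lepeltier and San Mart\'in to all dimensions.

The proof replaces compactness by the observation that approximate solutions can be pasted together after any time $t$, along any event known at $t$, and then continued backwards. Random subsequences in the manner of Kabanov and Stricker~\cite{KabanovStricker} turn this into convergence at finitely many times. A transfinite derivation and the abstract Mittag-Leffler argument~\cite[II.3.5]{Bourbaki} then give convergence on a dense set of times. The closest precursor we know is in discrete time, where Mertens and Parthasarathy~\cite{MertensParthasarathy} construct subgame-perfect equilibria from decreasing sequences of compact sets of continuation values. In continuous time, Wang~\cite{Wang} recently solved a particular family of two-dimensional quadratic BSDEs by iterating random compact convex sets until they become stationary. That argument relies on the geometry of the system, and neither result contains the other. Our example of a forgetful process is in the spirit of Tsirelson~\cite{Tsirelson} and of Ochs and Oseledets~\cite{OchsOseledets}.

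\medskip
Section~\ref{Preliminaries} fixes the framework and states the results. In Section~\ref{Selection} we prove the selection principle. Sections~\ref{Truncated} and~\ref{Path} solve \eqref{MIE} globally when $f$ has compact support in its last variable, first for general processes and then for path processes. Section~\ref{Proofs} contains the proofs of the main results.

\section{Preliminaries and main results}\label{Preliminaries}

In what follows, $S$ is a separable metrizable space, $T>0$, $k\in\N$, and $\mu$ is a finite atomless Borel measure on $[0,T]$. Euclidean norms are written $|\cdot|$. Numbered references to~\cite{Kalinin} follow its arXiv version.

\subsection{Time-space products and Markov processes}

We adopt the setting of~\cite{Kalinin}. The space $[0,T]\times S$ carries a pseudometric $d_{S}$ whose topology is coarser than the product topology. We take the time coordinate to be $d_{S}$-continuous, which is true in the examples of~\cite{Kalinin} and lets us glue maps in time. Borel measurability and continuity on $[0,T]\times S$ refer to $d_{S}$. A map is \emph{consistent} if it takes equal values at points of distance zero. It is \emph{right-continuous} if it is continuous at each $(r,x)$ along points $(s,y)$ with $s\geq r$.

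The Markov process $\mathscr{X}$ consists of an $S$-valued process $X$ on a space $(\Omega,\mathscr{F})$, adapted to a filtration $(\mathscr{F}_{t})_{t\in[0,T]}$, and of probability measures $P_{r,x}$ with the following properties.
\begin{enumerate}[(i)]
\item $P_{r,x}$-a.s.\ we have $d_{S}((s,X_{s}),(s,x))=0$ for all $s\leq r$.
\item For $B\in\mathscr{B}(S)$, the function $(r,x)\mapsto P_{r,x}(X_{t}\in B)$ is consistent and Borel on $[0,t]\times S$.
\item $P_{r,x}(X_{t}\in B|\mathscr{F}_{s})=P_{s,X_{s}}(X_{t}\in B)$ $P_{r,x}$-a.s.\ whenever $r\leq s\leq t$ and $B\in\mathscr{B}(S)$.
\end{enumerate}
As in~\cite{Kalinin}, $X$ is progressively measurable for its natural forward and backward filtrations. We call $\mathscr{X}$ \emph{(right-hand) Feller} if $(r,x)\mapsto E_{r,x}[\varphi(X_{t})]$ is (right-)continuous on $[0,t]\times S$ for each $t$ and each bounded continuous $\varphi$.

\begin{Definition}
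Let $S=C([0,T],\R^{d})$, write $x^{t}:=x(\cdot\wedge t)$, and let $d_{S}((r,x),(s,y))=|r-s|+\|x^{r}-y^{s}\|_{\infty}$. Then $\mathscr{X}$ is called a \emph{path process} if $X_{t}=(X_{T})^{t}$ for all $t\in[0,T]$.
\end{Definition}

This is the class in~\cite[Examples 2.1 and 2.6]{Kalinin}, and it contains the path-dependent diffusions. Here, consistent means \emph{non-anticipative}, that is, $u(t,x)=u(t,x^{t})$.

A map is \emph{universally measurable} if it is measurable for the completion of the Borel $\sigma$-field under every probability measure. Expectations, Fubini's theorem, and the Markov property extend to such maps by completion. On Polish spaces we use three further facts~\cite[Propositions 7.44, 7.46, and 7.49]{BertsekasShreve}. Compositions of universally measurable maps are universally measurable. So are their integrals with respect to Borel kernels. Finally, by the Jankov--von Neumann theorem, a Borel subset of a product all of whose vertical sections are non-empty contains the graph of a universally measurable map.

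\subsection{Regularity of the nonlinearity}

Let $D\in\mathscr{B}(\R^{k})$ have non-empty interior $D^{\circ}$ and let $f:[0,T]\times S\times D\rightarrow\R^{k}$ be measurable with respect to $\mathscr{B}([0,T]\times S)\otimes\mathscr{B}(D)$.

\begin{Definition}
\begin{enumerate}[(i)]
\item We write $f\in BC_{\mu}$ if, for $\mu$-a.e.\ $t$, the map $f(t,x,\cdot)$ is continuous for all $x\in S$, and if for each compact $K\subset D^{\circ}$ there is a $\mu$-integrable function $\oa$ such that $|f(t,\cdot,\cdot)|\leq\oa(t)$ on $S\times K$ for $\mu$-a.e.\ $t$.
\item We say that $f$ satisfies the \emph{one-sided Osgood condition} if for each compact $K\subset D^{\circ}$ there are a $\mu$-integrable $\lambda\geq0$ and a concave increasing $\rho:\R_{+}\rightarrow\R_{+}$, vanishing only at $0$ and with $\int_{0}^{1}dz/\rho(z)=\infty$, such that for $\mu$-a.e.\ $t$, all $x\in S$, and all $w,w'\in K$,
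\begin{equation}\label{Osgood}
\langle w-w',f(t,x,w)-f(t,x,w')\rangle\geq-\lambda(t)\rho(|w-w'|^{2}).
\end{equation}
\end{enumerate}
\end{Definition}

Every member of the locally Lipschitz class $BC_{\mu}^{1-}$ of~\cite{Kalinin} belongs to $BC_{\mu}$ and satisfies \eqref{Osgood} with $\rho(z)=z$.

\subsection{The terminal value problem}

Let $g:S\rightarrow D$ be Borel measurable and bounded, with $g(x)=g(y)$ whenever $(T,x)$ and $(T,y)$ have distance zero. An interval is \emph{admissible} if it equals $[t,T]$ or $(t,T]$ for some $t<T$.

\begin{Definition}
A \emph{generalized solution} to \eqref{MIE} on an admissible interval $I$ is a consistent universally measurable map $u:I\times S\rightarrow D$ for which the integrals in \eqref{MIE} converge absolutely and \eqref{MIE} holds for all $r\leq t$ in $I$ and all $x\in S$. If $u$ is Borel measurable, it is a \emph{solution}, and if $I=[0,T]$, it is \emph{global}. We call $u$ \emph{admissible} if $u([r,T]\times S)$ is relatively compact in $D^{\circ}$ for each $r\in I$. An admissible (generalized) solution is \emph{non-extendible} if it is not the restriction of an admissible (generalized) solution on a larger interval.
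\end{Definition}

By the Markov property, for $f\in BC_{\mu}$ and maps $u$ with the stated compactness property, \eqref{MIE} is equivalent to
\begin{equation}\label{Mild}
u(r,x)=E_{r,x}[g(X_{T})]-E_{r,x}\bigg[\int_{r}^{T}f(s,X_{s},u(s,X_{s}))\,\mu(ds)\bigg]\quad\text{on $I\times S$.}
\end{equation}
Continuity of solutions will be discussed under the following hypothesis:
\begin{equation}\label{Feller}\tag{F}
\text{$\mathscr{X}$ is (right-hand) Feller, and $g$ and $f(s,\cdot,\cdot)$ are continuous for $\mu$-a.e.\ $s$.}
\end{equation}

\subsection{The main results}

\begin{Theorem}\label{Main Theorem}
Let $D$ be convex, $f\in BC_{\mu}$, and $g$ be bounded away from $\partial D$. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $\mathscr{X}$ is a path process.
\item $k=1$.
\item $f$ satisfies the one-sided Osgood condition.
\end{enumerate}
Understand solutions in the generalized sense in case (a) and in the Borel sense in cases (b) and (c). Then \eqref{MIE} has an admissible solution, and each admissible solution is the restriction of a non-extendible one. If $u$ is non-extendible on $I$, then either $I=[0,T]$, or $I=(t^{-},T]$ and
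\begin{equation}\label{Blow-up}\tag{B}
\lim_{t\downarrow t^{-}}\inf_{x\in S}\min\bigg\{\mathrm{dist}(u(t,x),\partial D),\frac{1}{1+|u(t,x)|}\bigg\}=0.
\end{equation}
In case (c), the non-extendible solution is unique, and it is (right-)continuous under \eqref{Feller}.
\end{Theorem}

Case (c) contains~\cite[Theorem 2.9]{Kalinin}. The proofs of (b) and (c) adapt known arguments for BSDEs, see~\cite{LepeltierSanMartin} and~\cite{XuFan}, and the substance of the theorem lies in (a). Outside case (c) we do not assert continuity, and uniqueness fails already for $g=0$ and $f(t,x,w)=-\sqrt{|w|}$.

\begin{Corollary}\label{Global Corollary}
In the situation of Theorem~\ref{Main Theorem}, let $D=\R^{k}$ and $|f(t,x,w)|\leq\oa(t)(1+|w|)$ with a $\mu$-integrable $\oa$. Then every non-extendible admissible solution is global and bounded.
\end{Corollary}

The next result shows that the alternatives (a)--(c) cannot simply be omitted and that generalized solutions are needed in case (a).

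\begin{Theorem}\label{Counterexamples}
Let $k=2$, $D=\R^{2}$, $T=1$, $g=0$, and $\mu$ be the Lebesgue measure.
\begin{enumerate}[(i)]
\item There are a Feller process with continuous paths on a compact metric space and a bounded, jointly continuous $f$ such that \eqref{MIE} has no generalized solution on any admissible interval.
\item For the path process of a real Brownian motion run with a suitable deterministic clock, there is a bounded $f\in BC_{\mu}$ such that no generalized solution to \eqref{MIE}, on any admissible interval, is Borel measurable.
\end{enumerate}
\end{Theorem}

Both examples extend to $k>2$ by adding zero components. Our last result concerns BSDEs, where the nonlinearity may also depend on the martingale integrand. Let $W$ be a $d$-dimensional Brownian motion with its augmented filtration $(\mathscr{F}_{t})_{t\in[0,T]}$. We write $\mathscr{H}^{2}$ for the progressive processes in $L^{2}(dt\otimes P)$ and $\mathscr{S}^{2}$ for the continuous adapted processes with square-integrable supremum.

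\begin{Theorem}\label{BSDE Theorem}
Let $\xi\in L^{2}(\mathscr{F}_{T},\R^{k})$ and let $F:[0,T]\times\Omega\times\R^{k}\times\R^{k\times d}\rightarrow\R^{k}$ be progressive in $(t,\omega)$ and continuous in $(y,z)$. Assume that $|F(t,\omega,y,z)|\leq a_{t}(\omega)+C(|y|+|z|)$ for some $a\in\mathscr{H}^{2}$ and $C\geq0$. Then there is $(Y,Z)\in\mathscr{S}^{2}\times\mathscr{H}^{2}$ with
\[
Y_{t}=\xi+\int_{t}^{T}F(s,Y_{s},Z_{s})\,ds-\int_{t}^{T}Z_{s}\,dW_{s}\quad\text{for all $t\in[0,T]$ a.s.}
\]
\end{Theorem}

\section{Approach to the main results}

\subsection{A selection principle}\label{Selection}

In this section, $(\Omega,\mathscr{F},P)$ is a probability space whose $\sigma$-field is countably generated up to null sets, $Q\subset[0,T]$ is countable, and $(\mathscr{F}_{t})_{t\in Q}$ is a filtration. For $\pi\subset Q$ we set $E_{\pi}:=\prod_{t\in\pi}L^{0}(\mathscr{F}_{t},\R^{k})$. If $\pi$ is finite, then
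\[
d_{\pi}(Y,Y'):=\sum_{t\in\pi}E[|Y_{t}-Y'_{t}|\wedge1]
\]
makes $E_{\pi}$ a complete separable metric space.

\begin{Definition}
A set $L\subset E_{\pi}$ is \emph{backward stable} if it is non-empty and the following two conditions hold:
\begin{enumerate}[(i)]
\item For each $t\in\pi$ there is a finite random variable $R_{t}$ with $|Y_{t}|\leq R_{t}$ a.s.\ for all $Y\in L$.
\item For all $Y,Y'\in L$, $t\in\pi$, and $A\in\mathscr{F}_{t}$ there is $Y''\in L$ such that $Y''_{s}=\ind_{A}Y_{s}+\ind_{A^{c}}Y'_{s}$ for all $s\in\pi$ with $s\geq t$.
\end{enumerate}
\end{Definition}

Nothing is required of $Y''$ before time $t$. Backward stability is clearly preserved by restriction to a subset of $\pi$.

\begin{Lemma}\label{Intersection Lemma}
Let $\pi$ be finite and $L_{1}\supset L_{2}\supset\cdots$ be backward stable subsets of $E_{\pi}$. Then $\bigcap_{n}\overline{L_{n}}$ is backward stable. In particular, it is non-empty.
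\end{Lemma}

\begin{proof}
Write $\pi=\{t_{1}<\cdots<t_{m}\}$, let $p_{j}$ be the restriction to $\{t_{j},\dots,t_{m}\}$, and set $C_{j}:=\bigcap_{n}\overline{p_{j}L_{n}}$. We regard $C_{m+1}$ as a single point. Each $p_{j}L_{n}$ is closed under pasting finitely many of its elements along an $\mathscr{F}_{t_{j}}$-measurable partition. Hence $C_{j}$ has this property too, and $\overline{p_{j}L_{n}}$ is even closed under countable pasting.

We claim that each $\zeta\in C_{j+1}$ is the restriction of an element of $C_{j}$. Choose $Y^{n}\in p_{j}L_{n}$ whose restrictions to $\{t_{j+1},\dots,t_{m}\}$ converge to $\zeta$ a.s. Since $\sup_{n}|Y^{n}_{t_{j}}|<\infty$ a.s., there are $\mathscr{F}_{t_{j}}$-measurable random indices $\tau_{1}<\tau_{2}<\cdots$ such that $Y^{\tau_{i}}_{t_{j}}$ converges a.s.\ to some $y\in L^{0}(\mathscr{F}_{t_{j}},\R^{k})$, see~\cite{KabanovStricker}. Indeed, let $\tau_{i}$ be the first index after $\tau_{i-1}$ at which the first coordinate is within $1/i$ of its limit inferior, and refine in the same way for the other coordinates. As $\tau_{i}\geq i$, we have
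\[
Y^{\tau_{i}}=\sum_{n\geq i}\ind_{\{\tau_{i}=n\}}Y^{n}\in\overline{p_{j}L_{i}}.
\]
Moreover, $Y^{\tau_{i}}\rightarrow(y,\zeta)$ a.s. Thus $(y,\zeta)\in C_{j}$, as claimed.

It follows that $C_{1}\neq\emptyset$ and $C_{j}\subset p_{j}C_{1}$ for all $j$. The reverse inclusion holds by continuity. So $p_{j}C_{1}=C_{j}$ is closed under pasting along $\mathscr{F}_{t_{j}}$, which is condition (ii) for $C_{1}$. Condition (i) passes to closures.
\end{proof}

\begin{Proposition}\label{Selection Principle}
Let $\mathscr{A}_{1}\supset\mathscr{A}_{2}\supset\cdots$ be backward stable subsets of $E_{Q}$. Then there are $Y^{n}\in\mathscr{A}_{n}$ such that $(Y^{n}_{t})_{n\in\N}$ converges in probability for every $t\in Q$.
\end{Proposition}

\begin{proof}
Let $\pi_{1}\subset\pi_{2}\subset\cdots$ be finite sets with union $Q$, and let $q_{j}$ denote restriction to $\pi_{j}$. By a \emph{tower} we mean a sequence $(L_{j})_{j\in\N}$ of closed backward stable sets $L_{j}\subset E_{\pi_{j}}$ with $q_{j}L_{j+1}\subset L_{j}$ for all $j$. For countable ordinals $\gamma$ we define
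\[
L_{j}^{0}:=\bigcap_{n\in\N}\overline{q_{j}\mathscr{A}_{n}},\qquad
L_{j}^{\gamma+1}:=\bigcap_{l>j}\overline{q_{j}L_{l}^{\gamma}},\qquad
L_{j}^{\gamma}:=\bigcap_{\gamma'<\gamma}L_{j}^{\gamma'}\quad\text{if $\gamma$ is a limit.}
\]
By induction, $(L_{j}^{\gamma})_{j\in\N}$ is a tower and $L_{j}^{\gamma}$ decreases in $\gamma$. To see this, note that each of the three intersections can be taken along a decreasing sequence. For the second this holds because $(L_{l}^{\gamma})_{l\in\N}$ is a tower, and for the third because $\gamma$ has a cofinal sequence. So Lemma~\ref{Intersection Lemma} gives backward stability, and the inclusions $q_{j}L_{j+1}^{\gamma}\subset L_{j}^{\gamma}$ follow from the continuity of $q_{j}$.

In a space with a countable base, a decreasing family of closed sets indexed by the countable ordinals is eventually constant. As there are only countably many $j$, some countable $\gamma$ satisfies $L_{j}^{\gamma+1}=L_{j}^{\gamma}=:L_{j}$ for all $j$. In particular, $q_{j}L_{j+1}$ is dense in $L_{j}$. Starting from any $y^{1}\in L_{1}$, we can therefore choose $y^{j+1}\in L_{j+1}$ with $d_{\pi_{j}}(q_{j}y^{j+1},y^{j})<2^{-j}$. Then $(y^{j}_{t})_{j}$ is a Cauchy sequence in probability for each $t\in Q$. Since $y^{j}\in L_{j}^{0}$, there is $Y^{j}\in\mathscr{A}_{j}$ with $d_{\pi_{j}}(q_{j}Y^{j},y^{j})<2^{-j}$, and this sequence has the required property.
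\end{proof}

\subsection{Global existence for truncated nonlinearities}\label{Truncated}

We return to \eqref{MIE} and use the Lipschitz theory in the following form.

\begin{Proposition}[{\cite[Theorem 2.9, Proposition 2.10, and Lemma 4.2]{Kalinin}}]\label{Lipschitz}
Let $D=\R^{k}$ and suppose that $|f(t,x,w)|\leq\oa(t)$ and $|f(t,x,w)-f(t,x,w')|\leq\lambda(t)|w-w'|$ with $\mu$-integrable $\oa$ and $\lambda$. Then \eqref{MIE} has a unique bounded global solution. It is (right-)continuous under \eqref{Feller}. For $k=1$, it decreases when $f$ increases.
\end{Proposition}

This applies to any terminal time in $(0,T]$, by restricting $\mathscr{X}$. For the rest of Section 3, $f$ is \emph{truncated}. By this we mean that $D=\R^{k}$, each $f(t,x,\cdot)$ is continuous and vanishes outside a fixed compact set, and $|f(t,x,w)|\leq\oa(t)$ for a finite $\mu$-integrable Borel function $\oa$. The Borel functions
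\[
\delta_{n}(t,x):=\sup\{|f(t,x,w)-f(t,x,w')|\,:\,|w-w'|\leq1/n\}\leq2\oa(t)
\]
then decrease to zero pointwise. Let $f_{n}$ be the convolution of $f$, in the variable $w$, with a smooth probability density supported in the ball of radius $1/n$. Then Proposition~\ref{Lipschitz} applies to $f_{n}$, and
\begin{equation}\label{Mollification}
|f_{n}(t,x,w)|\leq\oa(t),\qquad|f_{n}(t,x,w)-f(t,x,w)|\leq\delta_{n}(t,x).
\end{equation}

\begin{Proposition}\label{Scalar Proposition}
If $k=1$, then \eqref{MIE} has a bounded global solution.
\end{Proposition}

\begin{proof}
The functions $\inf_{q\in\mathbb{Q}}\{f(t,x,q)+n\oa(t)|w-q|\}$ are bounded by $\oa(t)$, have the Lipschitz constant $n\oa(t)$, and increase to $f$ uniformly in $w$. By Proposition~\ref{Lipschitz}, the corresponding solutions decrease. They are uniformly bounded, and their limit satisfies \eqref{Mild} by dominated convergence.
\end{proof}

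\begin{Proposition}\label{Osgood Proposition}
If \eqref{Osgood} holds for all $w,w'\in\R^{k}$, then \eqref{MIE} has a bounded global solution $u$, which is (right-)continuous under \eqref{Feller}. Every bounded solution on an admissible interval is a restriction of $u$.
\end{Proposition}

\begin{proof}
Let $u'$ and $u''$ be bounded solutions on $[r,T]$, with terminal value $g$, for two nonlinearities $f'$ and $f''$ that are bounded by $\oa$ and differ from $f$ by at most $\delta_{n}$. Under $P_{r,x}$ set
\[
\Delta_{s}:=(u'-u'')(s,X_{s}),\quad h_{s}:=f'(s,X_{s},u'(s,X_{s}))-f''(s,X_{s},u''(s,X_{s})),\quad H_{t}:=\int_{t}^{T}h_{s}\,\mu(ds).
\]
Then $\Delta_{t}=-E_{r,x}[H_{t}|\mathscr{F}_{t}]$ and $|\Delta_{t}|\leq M:=1+2\int\oa\,d\mu$. Since $\mu$ is atomless, we have $|H_{t}|^{2}=2\int_{t}^{T}\langle h_{s},H_{s}\rangle\,\mu(ds)$. By \eqref{Osgood} and Jensen's inequality, $\phi(t):=E_{r,x}[|\Delta_{t}|^{2}]$ satisfies
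\[
\phi(t)\leq E_{r,x}[|H_{t}|^{2}]=-2E_{r,x}\bigg[\int_{t}^{T}\langle h_{s},\Delta_{s}\rangle\,\mu(ds)\bigg]\leq4Me_{n}(r,x)+2\int_{t}^{T}\lambda(s)\rho(\phi(s))\,\mu(ds),
\]
where $e_{n}(r,x):=E_{r,x}[\int_{r}^{T}\delta_{n}(s,X_{s})\,\mu(ds)]\downarrow0$. Bihari's inequality yields
\begin{equation}\label{Bihari}
|u'-u''|^{2}(r,x)\leq\Theta(e_{n}(r,x)),
\end{equation}
where $\Theta$ is the continuous increasing function given by $\Theta(0)=0$ and $\int_{4Me}^{\Theta(e)}dz/\rho(z)=2\int\lambda\,d\mu$ for $e>0$.

Taking $f'=f''=f$ and letting $n\uparrow\infty$ proves uniqueness. By \eqref{Mollification} and \eqref{Bihari}, the solutions $u_{n}$ for $f_{n}$ converge pointwise to a Borel map $u$ with $|u-u_{n}|^{2}\leq\Theta(e_{n})$, and $u$ satisfies \eqref{Mild} by dominated convergence. Under \eqref{Feller}, the maps $f_{n}(s,\cdot,\cdot)$ and $\delta_{n}(s,\cdot)$ are continuous for $\mu$-a.e.\ $s$. Hence $u_{n}$ is (right-)continuous by Proposition~\ref{Lipschitz}, and so is $e_{n}$, which is the solution for the nonlinearity $-\delta_{n}$ and terminal value $0$. The oscillation of $u$ (from the right) at $(r,x)$ is thus at most $2\Theta(e_{n}(r,x))^{1/2}$ for every $n$, so it vanishes.
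\end{proof}

\subsection{Global existence for path processes}\label{Path}

Let $\mathscr{X}$ be a path process and $f$ be truncated. Replacing $P_{r,x}$ by the law of $X_{T}$, we may assume that $\Omega=S$, $X_{t}(y)=y^{t}$, and $\mathscr{F}_{t}=\sigma(X_{t})$. Then $(r,x)\mapsto P_{r,x}=P_{r,x^{r}}$ is a Borel kernel with $P_{r,x}(X_{r}=x^{r})=1$, and for $s\geq r$ the measure $P_{s,X_{s}}$ is a conditional distribution of $P_{r,x}$ given $\mathscr{F}_{s}$.

A \emph{drift} is a non-anticipative universally measurable map $h:[0,T]\times S\rightarrow\R^{k}$ with $|h(s,y)|\leq\oa(s)$. Given $b\in(0,T]$ and a bounded universally measurable $\eta:S\rightarrow\R^{k}$, we put
\[
v_{h}^{b,\eta}(r,x):=E_{r,x}\bigg[\eta(X_{b})-\int_{r}^{b}h(s,X_{s})\,\mu(ds)\bigg]\quad\text{for $r\leq b$.}
\]
This map is bounded, non-anticipative, and universally measurable. It is Borel if $h$ and $\eta$ are. We say that $h$ \emph{solves $(b,\eta)$ from $(r,x)$} if
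\begin{equation}\label{Solves}
h(s,X_{s})=f(s,X_{s},v_{h}^{b,\eta}(s,X_{s}))\quad\text{$\mu\otimes P_{r,x}$-a.e.\ on $[r,b]\times\Omega$.}
\end{equation}
For $s\geq r$, the variable $v_{h}^{b,\eta}(s,X_{s})$ is the conditional expectation of $\eta(X_{b})-\int_{s}^{b}h(t,X_{t})\,\mu(dt)$ given $\mathscr{F}_{s}$ under $P_{r,x}$. This leads to an observation that we use repeatedly:
\begin{equation}\label{Null}
\begin{gathered}
\text{\eqref{Solves} depends only on $\eta(X_{b})$ up to $P_{r,x}$-null sets}\\
\text{and on $h(\cdot,X_{\cdot})$ on $[r,b]\times\Omega$ up to $\mu\otimes P_{r,x}$-null sets.}
\end{gathered}
\end{equation}
We solve \eqref{Solves} first from one point, then from all points at one time, and finally from all points at all times.

\begin{Proposition}\label{One Point}
Let $r<b$, $x\in S$, and $\eta$ be bounded and Borel measurable. Then some Borel drift solves $(b,\eta)$ from $(r,x)$.
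\end{Proposition}

\begin{proof}
Write $P:=P_{r,x}$ and $v_{h}:=v_{h}^{b,\eta}$, and let $Q\ni b$ be a countable dense subset of $(r,b]$. Let $\mathscr{D}_{n}$ be the set of Borel drifts $h$ with
\[
|h(s,X_{s})-f(s,X_{s},v_{h}(s,X_{s}))|\leq\delta_{n}(s,X_{s})\quad\text{$\mu\otimes P$-a.e.\ on $[r,b]\times\Omega$,}
\]
and let $\mathscr{A}_{n}:=\{(v_{h}(t,X_{t}))_{t\in Q}\,:\,h\in\mathscr{D}_{n}\}$. These sets decrease and are uniformly bounded. They are non-empty by \eqref{Mollification}, as we may take $h=f_{n}(\cdot,\cdot,u_{n})$ on $[0,b]$, where $u_{n}$ is the solution for $f_{n}$ with terminal value $x\mapsto\eta(x^{b})$ at time $b$.

To verify the pasting condition, let $h,h'\in\mathscr{D}_{n}$, $t\in Q$, and $B\in\mathscr{B}(S)$. For $s\geq t$ we set
\[
h''(s,y):=\ind_{B}(y^{t})h(s,y)+\ind_{B^{c}}(y^{t})h'(s,y).
\]
This determines $v_{h''}$ on $[t,b]\times S$. Since $X_{t}=y^{t}$ $P_{s,y}$-a.s.\ for $s\geq t$, we have $v_{h''}(s,y)=\ind_{B}(y^{t})v_{h}(s,y)+\ind_{B^{c}}(y^{t})v_{h'}(s,y)$ there. For $s<t$ we set $h'':=f_{n}(\cdot,\cdot,\tilde{u})$, where $\tilde{u}$ is the solution on $[0,t]$ for $f_{n}$ with terminal value $v_{h''}(t,\cdot)$. The Markov property gives $v_{h''}=\tilde{u}$ on $[0,t]\times S$, and hence $h''\in\mathscr{D}_{n}$. So $\mathscr{A}_{n}$ is backward stable.

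By Proposition~\ref{Selection Principle}, there are $h_{n}\in\mathscr{D}_{n}$ such that, with $v_{n}:=v_{h_{n}}$, the sequence $v_{n}(t,X_{t})$ converges in $L^{1}(P)$ for each $t\in Q$. For $r\leq s\leq t$ and $t\in Q$,
\[
E[|v_{n}-v_{m}|(s,X_{s})]\leq E[|v_{n}-v_{m}|(t,X_{t})]+2\int_{s}^{t}\oa\,d\mu.
\]
As $\mu$ is atomless, $v_{n}(s,X_{s})$ converges in $L^{1}(P)$ for every $s\in[r,b]$. Thus $v_{n}(\cdot,X_{\cdot})$ converges in $L^{1}(\mu\otimes P)$ and, after passing to a subsequence, almost everywhere. Let $v:=\lim_{n}v_{n}$ where this limit exists and $v:=0$ elsewhere, and let $h:=f(\cdot,\cdot,v)$. Because $\delta_{n}\rightarrow0$ and $f$ is continuous in $w$, we have $h_{n}(\cdot,X_{\cdot})\rightarrow h(\cdot,X_{\cdot})$ a.e.\ on $[r,b]\times\Omega$. Dominated convergence gives $v_{n}(s,X_{s})\rightarrow v_{h}(s,X_{s})$ in $L^{1}(P)$ for each $s\in[r,b]$. Therefore $v(\cdot,X_{\cdot})=v_{h}(\cdot,X_{\cdot})$ a.e., which is \eqref{Solves}.
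\end{proof}

\begin{Lemma}\label{One Time}
Let $c<b$ and $\eta$ be bounded and universally measurable. Then there is a drift that solves $(b,\eta)$ from $(c,x)$ for every $x\in S$.
\end{Lemma}

\begin{proof}
We code functions by points of $\N^{\N}$. On a Polish space, enumerate as $\varphi_{1},\varphi_{2},\dots$ the $\mathbb{Q}^{k}$-valued simple functions over a countable algebra that generates the Borel sets. They are dense in $L^{1}(\nu)$ for every finite measure $\nu$. For $\mathbf{i}=(i_{n})\in\N^{\N}$ let $\varphi_{\mathbf{i}}:=\lim_{n}\varphi_{i_{n}}$ where this limit exists and $\varphi_{\mathbf{i}}:=0$ elsewhere. Then $(\mathbf{i},z)\mapsto\varphi_{\mathbf{i}}(z)$ is Borel, and each $\nu$-integrable map agrees $\nu$-a.e.\ with some $\varphi_{\mathbf{i}}$.

We use this on $S$ and let $\eta_{\mathbf{i}}$ be the projection of $\varphi_{\mathbf{i}}$ onto the centered ball of radius $\sup|\eta|$. Let $i_{n}(x)$ be the least $i$ with $E_{c,x}[|\eta-\varphi_{i}|(X_{b})]<2^{-n}$. Then $x\mapsto\mathbf{i}(x)$ is universally measurable and
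\[
\eta_{\mathbf{i}(x)}(X_{b})=\eta(X_{b})\quad\text{$P_{c,x}$-a.s.}
\]
We also use the coding on $[0,T]\times S$ with its product topology, and let $h_{\mathbf{j}}(s,y)$ be the projection of $\varphi_{\mathbf{j}}(s,y^{s})$ onto the centered ball of radius $\oa(s)$.

The set of all $(x,\mathbf{i},\mathbf{j})$ such that $h_{\mathbf{j}}$ solves $(b,\eta_{\mathbf{i}})$ from $(c,x)$ is Borel, since it is the zero set of the Borel function
\[
(x,\mathbf{i},\mathbf{j})\mapsto E_{c,x}\bigg[\int_{c}^{b}\big|h_{\mathbf{j}}(s,X_{s})-f\big(s,X_{s},v_{h_{\mathbf{j}}}^{b,\eta_{\mathbf{i}}}(s,X_{s})\big)\big|\,\mu(ds)\bigg].
\]
Its section over each $(x,\mathbf{i})$ is non-empty, by Proposition~\ref{One Point} and \eqref{Null}. So it contains the graph of a universally measurable map $J:S\times\N^{\N}\rightarrow\N^{\N}$. Define $h(s,y):=h_{J(y^{c},\mathbf{i}(y^{c}))}(s,y)$ for $s\geq c$ and $h(s,y):=0$ for $s<c$. This is a drift, and under $P_{c,x}$ it agrees on $[c,b]$ with $h_{J(x^{c},\mathbf{i}(x^{c}))}$. The claim follows from \eqref{Null}.
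\end{proof}

\begin{Proposition}\label{Path Proposition}
For every bounded universally measurable $g:S\rightarrow\R^{k}$, the problem \eqref{MIE} has a bounded global generalized solution.
\end{Proposition}

\begin{proof}
Write $v_{h}:=v_{h}^{T,g}$ and $R_{h}:=|h-f(\cdot,\cdot,v_{h})|$. We call $h$ \emph{exact at $r$} if it solves $(T,g)$ from $(r,x)$ for all $x\in S$. Let $c_{0}=0,c_{1},c_{2},\dots$ be distinct and dense in $[0,T)$. We construct drifts $h_{n}$, exact at $c_{0},\dots,c_{n}$, such that
\begin{equation}\label{Agreement}
h_{n+1}(\cdot,X_{\cdot})=h_{n}(\cdot,X_{\cdot})\quad\text{$\mu\otimes P_{c_{i},x}$-a.e.\ on $[c_{i},T]\times\Omega$ for all $i\leq n$ and $x\in S$.}
\end{equation}

Lemma~\ref{One Time} provides $h_{0}$. Given $h_{n}$, let $c:=c_{n+1}$, let $b$ be the least of $c_{0},\dots,c_{n},T$ that exceeds $c$, and let $\eta:=v_{h_{n}}(b,\cdot)$. The set
\[
B:=\bigg\{x\in S\,:\,E_{c,x}\bigg[\int_{c}^{b}R_{h_{n}}(s,X_{s})\,\mu(ds)\bigg]>0\bigg\}
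\]
is universally measurable, and $x\in B$ if and only if $x^{c}\in B$. Let $h'$ solve $(b,\eta)$ from all points $(c,x)$, as in Lemma~\ref{One Time}. We define $h_{n+1}(s,y):=h'(s,y)$ if $c\leq s<b$ and $y^{c}\in B$, and $h_{n+1}(s,y):=h_{n}(s,y)$ otherwise.

Let $i\leq n$. If $c_{i}>c$, then $c_{i}\geq b$ and nothing has changed on $[c_{i},T]$. If $c_{i}<c$, then exactness at $c_{i}$ and the Markov property give $P_{c_{i},x}(X_{c}\in B)=0$ for all $x$. Hence \eqref{Agreement} holds, and $h_{n+1}$ is exact at $c_{0},\dots,c_{n}$ by \eqref{Null}.

It is also exact at $c$. Indeed, $R_{h_{n+1}}=R_{h_{n}}$ on $[b,T]\times S$. So $R_{h_{n+1}}(\cdot,X_{\cdot})$ vanishes $\mu\otimes P_{c,x}$-a.e.\ on $[b,T]\times\Omega$, because $b=T$ or $h_{n}$ is exact at $b$. On $[0,b]\times S$ we have $v_{h_{m}}=v_{h_{m}}^{b,\eta}$ for $m\in\{n,n+1\}$. Under $P_{c,x}$, the drift $h_{n+1}$ agrees on $[c,b)$ with $h'$ if $x\in B$ and with $h_{n}$ if $x\notin B$. In both cases it solves $(b,\eta)$ from $(c,x)$. This completes the construction.

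Now let $h:=\lim_{n}h_{n}$ where the limit exists and $h:=0$ elsewhere. By \eqref{Agreement} and \eqref{Null}, the drift $h$ is exact at every $c_{i}$. For arbitrary $(r,x)$ and each $c_{i}>r$, the Markov property gives $E_{r,x}[\int_{c_{i}}^{T}R_{h}(s,X_{s})\,\mu(ds)]=0$. Letting $c_{i}\downarrow r$, we see that $h$ is exact at $r$. Thus $u:=v_{h}$ satisfies \eqref{Mild}.
\end{proof}

\section{Proofs of the main results}\label{Proofs}

\subsection{Proofs of Theorem~\ref{Main Theorem} and Corollary~\ref{Global Corollary}}

\begin{proof}[Proof of Theorem~\ref{Main Theorem}]
Throughout, measurable means universally measurable in case (a) and Borel measurable otherwise. We write $K_{\varepsilon}$ for the closed $\varepsilon$-neighborhood of a set $K$.

\emph{Truncation.} For a compact $K\subset D^{\circ}$, take an $L$-Lipschitz function $\chi:\R^{k}\rightarrow[0,1]$ with compact support $C\subset D^{\circ}$ and $\chi=1$ on $K$. Let $f^{K}:=\chi f$, extended by zero and set to zero on a suitable $\mu$-null set of times. Then $f^{K}$ is truncated. In case (c), let $\oa$, $\lambda$, and $\rho$ belong to $C$. Suppressing $(t,x)$, we have for $w,w'\in C$
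\begin{align*}
\langle w-w',f^{K}(w)-f^{K}(w')\rangle&=\chi(w)\langle w-w',f(w)-f(w')\rangle+(\chi(w)-\chi(w'))\langle w-w',f(w')\rangle\\
&\geq-\lambda\rho(|w-w'|^{2})-L\oa|w-w'|^{2}.
\end{align*}
If $w'\notin C$, then $|f^{K}(w)-f^{K}(w')|\leq L\oa|w-w'|$. So $f^{K}$ satisfies \eqref{Osgood} on $\R^{k}$ with $\lambda+L\oa$ and $\rho(z)+z$. The latter function is again admissible in \eqref{Osgood}, since $\rho(z)\geq\rho(1)z$ on $[0,1]$.

\emph{Local existence.} Let $t\in(0,T]$ and let $\eta$ be a consistent measurable terminal value at time $t$ whose range is relatively compact in $D^{\circ}$. As $D^{\circ}$ is convex, this range lies in a compact convex $K\subset D^{\circ}$. Choose $\varepsilon>0$ with $K_{\varepsilon}\subset D^{\circ}$. By Proposition~\ref{Path Proposition}, \ref{Scalar Proposition}, or~\ref{Osgood Proposition}, there is a bounded solution $u$ on $[0,t]$ for $f^{K_{\varepsilon}}$ with $u(t,\cdot)=\eta$. In case (a), the terminal time $t$ is reduced to $T$ by setting the nonlinearity to zero after $t$ and using the terminal value $x\mapsto\eta(x^{t})$.

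If $\oa$ bounds $f^{K_{\varepsilon}}$, then $u(r,x)$ lies within distance $\int_{r}^{t}\oa\,d\mu$ of $E_{r,x}[\eta(X_{t})]\in K$. So $u$ is $K_{\varepsilon}$-valued, and solves the equation for $f$, on some interval $[t-\alpha,t]$. Taking $t=T$ and $\eta=g$, we obtain an admissible solution. By gluing, we also see that every admissible solution on an interval $[t,T]$ with $t>0$ can be extended.

\emph{Non-extendible solutions.} A chain of admissible solutions, ordered by extension, has a countable cofinal subchain. Its union is therefore measurable, and it is an admissible solution. By Zorn's lemma, each admissible solution has a non-extendible extension.

Let $u$ be non-extendible on $I\neq[0,T]$. By the previous step, $I=(t^{-},T]$. Suppose that \eqref{Blow-up} fails. Then there are $t_{n}\downarrow t^{-}$ in $I$ and a compact convex $K\subset D^{\circ}$ with $u(t_{n},S)\subset K$ for all $n$. Choose $\varepsilon>0$ with $K_{2\varepsilon}\subset D^{\circ}$, a $\mu$-integrable bound $\oa$ for $f$ on $K_{2\varepsilon}$, and $n$ with $\int_{t^{-}}^{t_{n}}\oa\,d\mu\leq\varepsilon$. Set
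\[
s_{*}:=\inf\{s\in(t^{-},t_{n}]\,:\,u([s,t_{n}]\times S)\subset K_{2\varepsilon}\}.
\]
For $s\in I\cap[s_{*},t_{n}]$, equation \eqref{MIE} between $s$ and $t_{n}$ shows that $u(s,S)\subset K_{\varepsilon}$. Assume that $s_{*}>t^{-}$. By admissibility, $|f(s,y,u(s,y))|$ is bounded near $s_{*}$ by a $\mu$-integrable function of $s$. Since $K_{\varepsilon}$ is convex, \eqref{MIE} between $s$ and $s_{*}$ gives $u(s,S)\subset K_{2\varepsilon}$ for all $s<s_{*}$ close to $s_{*}$, a contradiction. Hence $u((t^{-},t_{n}]\times S)\subset K_{\varepsilon}$. By the Markov property and dominated convergence,
\[
u(t^{-},x):=\lim_{m\uparrow\infty}E_{t^{-},x}[u(t_{m},X_{t_{m}})]\in K_{\varepsilon}
\]
exists and equals the right-hand side of \eqref{Mild} at $(t^{-},x)$. This extends $u$ to an admissible solution on $[t^{-},T]$, which is impossible. Thus \eqref{Blow-up} holds.

\emph{Uniqueness and continuity in case (c).} Two admissible solutions on $[r,T]$ take values in a common compact $K\subset D^{\circ}$. By Proposition~\ref{Osgood Proposition}, both are restrictions of the global solution for $f^{K}$, which is (right-)continuous under \eqref{Feller}. As $r$ is arbitrary, the remaining assertions follow.
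\end{proof}

\begin{proof}[Proof of Corollary~\ref{Global Corollary}]
The function $M(r):=\sup_{[r,T]\times S}|u|$ is finite and monotone on $I$, and \eqref{Mild} gives $M(r)\leq\sup|g|+\int_{r}^{T}\oa(1+M)\,d\mu$. By Gronwall's inequality, $u$ is bounded. As $\partial D=\emptyset$, this excludes \eqref{Blow-up}.
\end{proof}

\subsection{Proof of Theorem~\ref{BSDE Theorem}}

\begin{proof}[Proof of Theorem~\ref{BSDE Theorem}]
Multiply $F$ by $\ind_{\{a_{t}\leq n\}}$ and by a continuous compactly supported cut-off in $(y,z)$ that equals one on the ball of radius $n$, and mollify in $(y,z)$ at scale $1/n$. The resulting generator $F_{n}$ is Lipschitz continuous in $(y,z)$ uniformly in $(t,\omega)$. It satisfies $|F_{n}|\leq a_{t}+C(2+|y|+|z|)$, and $F_{n}(t,\omega,\cdot,\cdot)\rightarrow F(t,\omega,\cdot,\cdot)$ locally uniformly.

For each bounded $\N$-valued progressive process $\nu$, the generator $F_{\nu_{t}(\omega)}(t,\omega,y,z)$ is uniformly Lipschitz continuous. By~\cite{PardouxPeng}, the BSDE with this generator and terminal value $\xi$ has a unique solution $(Y^{\nu},Z^{\nu})\in\mathscr{S}^{2}\times\mathscr{H}^{2}$, and uniqueness holds on each interval $[t,T]$. It\^o's formula for $e^{\gamma t}|Y^{\nu}_{t}|^{2}$, with $\gamma$ large in terms of $C$, gives the usual estimate
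\begin{equation}\label{A priori}
|Y_{t}^{\nu}|^{2}+E\bigg[\int_{t}^{T}|Z_{s}^{\nu}|^{2}\,ds\,\bigg|\,\mathscr{F}_{t}\bigg]\leq c\,E\bigg[|\xi|^{2}+\int_{0}^{T}(1+a_{s}^{2})\,ds\,\bigg|\,\mathscr{F}_{t}\bigg].
\end{equation}
Here and below, $c$ is a constant that does not depend on $\nu$.

Let $Q\ni T$ be countable and dense in $[0,T]$, and set $\mathscr{A}_{n}:=\{(Y_{t}^{\nu})_{t\in Q}\,:\,\nu\geq n\}$. Given $\nu,\nu'\geq n$, $t\in Q$, and $A\in\mathscr{F}_{t}$, let $\nu''$ equal $n$ on $[0,t]$ and $\ind_{A}\nu+\ind_{A^{c}}\nu'$ on $(t,T]$. Uniqueness on $[t,T]$ gives $Y^{\nu''}=\ind_{A}Y^{\nu}+\ind_{A^{c}}Y^{\nu'}$ there. Together with \eqref{A priori}, this shows that $\mathscr{A}_{n}$ is backward stable.

By Proposition~\ref{Selection Principle}, there are $\nu_{n}\geq n$ such that $Y^{n}:=Y^{\nu_{n}}$ converges at each $t\in Q$ in probability, and hence in $L^{2}$ by \eqref{A priori}. Put $Z^{n}:=Z^{\nu_{n}}$ and $G^{n}:=F_{\nu_{n}}(\cdot,Y^{n},Z^{n})$. The sequence $(G^{n})$ is bounded in $\mathscr{H}^{2}$. Therefore, for $s\leq t$ and $t\in Q$,
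\[
\|Y_{s}^{n}-Y_{s}^{m}\|_{L^{2}}\leq\|Y_{t}^{n}-Y_{t}^{m}\|_{L^{2}}+c\sqrt{t-s}.
\]
So $Y_{s}^{n}$ converges in $L^{2}$ for every $s$, and $(Y^{n})$ converges in $\mathscr{H}^{2}$ to some $Y$. By It\^o's formula,
\[
\|Z^{n}-Z^{m}\|_{\mathscr{H}^{2}}^{2}\leq2\|Y^{n}-Y^{m}\|_{\mathscr{H}^{2}}\|G^{n}-G^{m}\|_{\mathscr{H}^{2}},
\]
so $(Z^{n})$ converges in $\mathscr{H}^{2}$ to some $Z$. Along a subsequence both converge a.e., and $\nu_{n}\geq n$ implies that $G^{n}\rightarrow F(\cdot,Y,Z)$ a.e. By the growth bound and Vitali's theorem, this convergence holds in $\mathscr{H}^{2}$. Doob's inequality now shows that the subsequence of $(Y^{n})$ converges in $\mathscr{S}^{2}$, and we may pass to the limit in the equation.
\end{proof}

\subsection{Proof of Theorem~\ref{Counterexamples}}

Both examples are assembled from the same parts. For $n\in\N_{0}$ let $t_{n}:=1-2^{-n}$ and $\varepsilon_{n}:=4^{-n}$. We call $[t_{n},t_{n+1}]$ \emph{level $n$} and divide it into nine \emph{slots} of length $\ell_{n}:=2^{-n-1}/9$, numbered from right to left. Let $\mathbf{e}_{n}$ be the first unit vector of $\R^{2}$ for even $n$ and the second for odd $n$. On level $n$ we use the coordinates
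\[
w=p\,\mathbf{e}_{n+1}+q\,\mathbf{e}_{n}.
\]

On each slot of level $n$ we put $f(t,x,w):=-\psi(t)\mathbf{v}(x,w)$. Here, $\mathbf{v}$ is a vector field with $|\mathbf{v}|\leq8\varepsilon_{n}$, and $\psi\leq2/\ell_{n}$ is the triangular probability density on the slot. We also set $f(1,\cdot,\cdot):=0$. Then $f$ is bounded and tends to zero uniformly as $t\uparrow1$. If the process is at rest during a slot, then \eqref{MIE} is an ordinary differential equation there. In that case, the value of $u$ at the left endpoint arises from its value at the right endpoint by following a solution to $\dot{w}=\mathbf{v}(x,w)$ for one unit of time.

With $\varepsilon=\varepsilon_{n}$ and $\theta_{M}(z):=2\sqrt{M}\,\mathrm{sgn}(z)\sqrt{|z|\wedge M}$, we use the following operations on $q$, during which $p$ is constant, and their analogues for $p$.
\begin{itemize}
\item A \emph{shear} $\dot{q}=\varphi(x,p)$ adds $\varphi(x,p)$ to $q$.
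\item The \emph{reset} $\dot{q}=-\theta_{4\varepsilon}(q)$ sends every $q$ with $|q|\leq4\varepsilon$ to $0$.
\item The \emph{amplification} $\dot{q}=\theta_{\varepsilon}(q)$ changes $q$ by at most $2\varepsilon$. From $q\neq0$ its solution is unique. The resulting map $\Lambda$ is odd, preserves the sign, and satisfies $|\Lambda(q)|\geq\varepsilon$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{Counterexamples}(i)]
Let $S:=[0,1]^{\N_{0}}$, let $d_{S}$ be a product metric, and let $J_{n}$ be slot 1 of level $n$. Under $P_{r,x}$ the process is deterministic, and the $n$-th coordinate of $X_{t}$ is $(x_{n}-\mu([r,t]\cap J_{n})/\ell_{n})^{+}$. So this coordinate is erased during $J_{n}$. The flow is jointly continuous in $(r,t,x)$, and hence defines a Feller process with continuous paths.

Let $\Phi(z):=2\,\mathrm{dist}(z,\mathbb{Z})$. On level $n$ we use the shear $\dot{q}=\varepsilon_{n}\Phi(x_{n}+p/\varepsilon_{n+1})$ in slot 2, the reset of $p$ in slot 3, and $\mathbf{v}=0$ otherwise. Then $f$ is jointly continuous.

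Suppose that $u$ is a generalized solution on an interval containing $t_{m}$, and let $n\geq m$. By \eqref{MIE}, we have $|u(t_{n+1},\cdot)|\leq9\sum_{j>n}\varepsilon_{j}=3\varepsilon_{n}$. So the reset on level $n$ succeeds, and $u(t_{n},\cdot)$ is a multiple of $\mathbf{e}_{n}$. Define $\zeta_{n}$ by
\[
u(t_{n},(0,\dots,0,x_{n},x_{n+1},\dots))=\varepsilon_{n}\zeta_{n}(x)\,\mathbf{e}_{n}.
\]
Then $\zeta_{n}$ is a universally measurable function of $(x_{j})_{j\geq n}$. Following the slots of level $n$, we find that
\[
\zeta_{n}=\Phi(x_{n}+\zeta_{n+1})\quad\text{for all $n\geq m$.}
\]

Let the coordinates $x_{j}$ be independent and uniform on $[0,1]$. For each $c\in\R$, the map $\Phi(c+\cdot)$ preserves the uniform law on $[0,1]$. Since $x_{n}$ is independent of $\zeta_{n+1}$, every $\zeta_{n}$ is uniform. For fixed $x_{0},\dots,x_{n-1}$, the variable $\zeta_{m}$ is the image of $\zeta_{n}$ under a composition of such maps, so it is still uniform. Hence $\zeta_{m}$ is independent of $(x_{0},\dots,x_{n-1})$ for every $n$, and therefore of itself. This is impossible for a uniform variable.
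\end{proof}

For the second example, let $\mathrm{Tr}$ be the Polish space of \emph{trees}, that is, of possibly empty sets of finite sequences in $\N$ that are closed under initial segments. For a well-founded tree $\mathcal{T}$ and a finite sequence $\mathbf{s}$, define recursively $V(\mathcal{T},\mathbf{s}):=1$ if $\mathbf{s}\in\mathcal{T}$ and $V(\mathcal{T},\mathbf{s}j)=0$ for all $j\in\N$, and $V(\mathcal{T},\mathbf{s}):=0$ otherwise. The following is a standard consequence of the non-collapse of the Borel hierarchy.

\begin{Lemma}\label{Tree Lemma}
There is no Borel set $B\subset\mathrm{Tr}$ such that a well-founded tree $\mathcal{T}$ lies in $B$ exactly when $V(\mathcal{T},\emptyset)=1$.
\end{Lemma}

\begin{proof}
Consider the sets $\{z\in2^{\N}\,:\,V(\tau(z),\emptyset)=1\}$, where $\tau:2^{\N}\rightarrow\mathrm{Tr}$ is continuous with well-founded values. Using the trees $\{\emptyset\}$ and $\emptyset$, we see that they include the clopen sets. By attaching the trees $\tau_{1}(z),\tau_{2}(z),\dots$ to a new root, we see that along with $A_{1},A_{2},\dots$ they include $\bigcap_{j}A_{j}^{c}$. So they include all Borel sets. If $B$ existed and were of class $\boldsymbol{\Sigma}^{0}_{\gamma}$, then all Borel subsets of $2^{\N}$ would be of this class, being continuous preimages of $B$. This contradicts the strictness of the Borel hierarchy~\cite[Theorem 22.4]{Kechris}.
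\end{proof}

\begin{proof}[Proof of Theorem~\ref{Counterexamples}(ii)]
Let $S:=C([0,1],\R)$ and let $\sigma$ be the indicator function of the union of slots 1 and 5 of all levels. Let $P_{r,x}$ be the law of the path that equals $x$ on $[0,r]$ and $x(r)+\int_{r}^{t}\sigma\,dW$ at times $t>r$, where $W$ is a Brownian motion.

Fix a Borel isomorphism $\iota:\R\rightarrow\mathrm{Tr}$ and a partition of $\R$ into non-degenerate intervals $U_{1},U_{2},\dots$. Let $j_{n}(x)$ be the index of the interval that contains the increment of $x$ over slot 1 of level $n$. The sequence $\mathbf{s}_{n}(x):=(j_{0}(x),\dots,j_{n-1}(x))$ is determined by $x^{t_{n}}$.

On level $n$ we set $\mathbf{v}:=0$ if $\mathbf{s}_{n}(x)\notin\iota(x(0))$. Otherwise, write $\varepsilon=\varepsilon_{n}$ and $\ell=\ell_{n}$, let $[\alpha,\beta]$ be slot 5, put $\kappa(p):=(p^{+}/\varepsilon)\wedge1$, and use the following fields. The coordinate that is not mentioned has velocity zero.
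\begin{center}
\begin{tabular}{cl@{\qquad}cl}
slot & field & slot & field\\ \hline
1 & $\mathbf{v}=0$ & 6 & reset of $q$\\
2 & $\dot{q}=\varepsilon\tanh\big(x(\beta)-x(\beta-\ell\kappa(p))\big)$ & 7 & amplification of $p$\\
3 & amplification of $q$ & 8 & $\dot{q}=p^{-}\wedge\varepsilon$\\
4 & $\dot{p}=-(\varepsilon-|q|)^{+}$ & 9 & reset of $p$\\
5 & $\dot{p}=-(|q|\wedge\varepsilon)/4$ & &
\end{tabular}
\end{center}
Since slot 2 lies to the right of $\beta$, the map $f$ is non-anticipative. It is bounded and belongs to $BC_{\mu}$.

Let $u$ be a generalized solution on an interval containing $t_{m}$. We claim that, whenever $\mathcal{T}=\iota(x(0))$ is well-founded and $n\geq m$,
\begin{equation}\label{Tree Value}
u(t_{n},x)=\varepsilon_{n}V(\mathcal{T},\mathbf{s}_{n}(x))\,\mathbf{e}_{n}.
\end{equation}
Write $\mathbf{s}:=\mathbf{s}_{n}(x)$. If $\mathbf{s}\notin\mathcal{T}$, then $f$ vanishes along all continuations of $x^{t_{n}}$, and both sides are zero. Let $\mathbf{s}\in\mathcal{T}$. By well-founded induction we may assume that \eqref{Tree Value} holds at time $t_{n+1}$ for all these continuations. At the left endpoint of slot 1, the value of $u$ on each of them then has the coordinates
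\[
q=0,\qquad p=a:=\varepsilon_{n+1}\sum_{j\in\N}c_{j}V(\mathcal{T},\mathbf{s}j)\in[0,\varepsilon/4],
\]
where $c_{j}>0$ is the probability that the increment falls into $U_{j}$. Thus $a=0$ if and only if $V(\mathcal{T},\mathbf{s})=1$.

The process is at rest during slots 2--4. So at time $\beta$ we have $q=\eta$ and $p=a-(\varepsilon-|\eta|)^{+}$, where $\eta$ is a function of the path up to $\beta$ with $|\eta|\leq3\varepsilon$. Let $y$ be a continuation of $x^{t_{n}}$. During slot 5 and under $P_{\alpha,y}$, the $q$-coordinate of $u(s,X_{s})$ is the martingale $q_{s}=E_{\alpha,y}[\eta|\mathscr{F}_{s}]$. The $p$-coordinate of $u(\alpha,y)$ is
\[
p_{\alpha}=a-E_{\alpha,y}[(\varepsilon-|\eta|)^{+}]-\frac{1}{4}\int_{\alpha}^{\beta}\psi(s)E_{\alpha,y}[|q_{s}|\wedge\varepsilon]\,ds.
\]

If $a>0$, then a.s.\ $\eta=\Lambda(\varepsilon\tanh G)$, where $G$ is the Gaussian increment of the path over $[\beta-\ell a/\varepsilon,\beta]$. Hence $|\eta|\geq\varepsilon$, and by symmetry $q_{s}=0$ for $s\leq\beta-\ell a/\varepsilon$. Since $\psi\leq2/\ell$, we obtain $p_{\alpha}\geq a/2>0$.

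If $a=0$, then $p_{\alpha}\leq0$. Equality would require that $|\eta|\geq\varepsilon$ a.s.\ and that $q_{s}=0$ a.s.\ for almost all $s<\beta$. But paths are continuous, so martingale convergence gives $q_{s}\rightarrow\eta$ in $L^{1}$ as $s\uparrow\beta$. Therefore $p_{\alpha}<0$.

In both cases $|p_{\alpha}|\leq2\varepsilon$ and $|q_{\alpha}|\leq3\varepsilon$. The process is at rest during slots 6--9. Slot 6 sets $q$ to zero, and slot 7 gives $\varepsilon\leq|p|\leq4\varepsilon$ without changing the sign of $p$. Slot 8 then sets $q$ to $\varepsilon V(\mathcal{T},\mathbf{s})$, and slot 9 sets $p$ to zero. This proves \eqref{Tree Value}.

Finally, let $\mathbf{s}_{*}$ be the common value of $\mathbf{s}_{m}$ on constant paths. For $\mathcal{T}\in\mathrm{Tr}$, let $\mathcal{T}_{*}$ consist of the proper initial segments of $\mathbf{s}_{*}$ and the sequences $\mathbf{s}_{*}\mathbf{s}$ with $\mathbf{s}\in\mathcal{T}$. Let $x_{\mathcal{T}}$ be the constant path with value $\iota^{-1}(\mathcal{T}_{*})$, which depends on $\mathcal{T}$ in a Borel manner. By \eqref{Tree Value}, a well-founded $\mathcal{T}$ satisfies $u(t_{m},x_{\mathcal{T}})\neq0$ exactly when $V(\mathcal{T},\emptyset)=1$. By Lemma~\ref{Tree Lemma}, $u$ is not Borel measurable.
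\end{proof}

\end{document}
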